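# Local Hecke orbits at basic points are dense in central leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The automorphism group of a $p$-divisible group acts on its characteristic $p$ deformation space. For an isoclinic group of any dimension and height, we prove that every orbit of an open subgroup is locally Zariski dense in its central leaf. Hence the invariant closed formal subvarieties are exactly those saturated for Oort's foliation. The result holds for every prime $p$, and with polarizations, endomorphisms or crystalline tensors. Its one-dimensional case is the special-fibre part of Chai's conjecture on Lubin–Tate space, which was proved in 2026.

## 1. Introduction

### 1.1. The problem and previous results

Let $k$ be an algebraically closed field of characteristic $p$, and let $X_0$ be a $p$-divisible group over $k$. Let $R=k[[t_1,\dots,t_d]]$ be its equal-characteristic deformation ring, and let $\mathcal X$ be the universal group over $\operatorname{Spec}R$.

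*Which closed subvarieties of $\operatorname{Spec}R$ are stable under an open subgroup of $\operatorname{Aut}(X_0)$?*

This is the local form of the Hecke orbit problem. By the local stabilizer principle of Chai and Oort [CO1], the completion of a Hecke-stable subvariety of $\mathcal A_g$ at a supersingular point has the polarized version of this invariance. The best previous results are as follows.

* **Dimension one.** Chai [Ch] raised the question for Lubin–Tate space, where the expected answer is the list of height strata. Barthel, Heard and Naumann [BHN] related it to the Hovey–Strickland conjecture and treated height two. All heights were settled in 2026 by Ma [Ma], in [OAI], and by Ningyi Li (as reported in [Ma]). Ma's proof uses that a one-dimensional group has at most two slopes, so that its formal leaf is a commutative formal group.
* **Global subvarieties.** The Hecke orbit conjecture was proved by Chai and Oort [CO2] for $\mathcal A_g$, and by D'Addezio and van Hoften [DvH] for Hodge type at odd primes of good reduction. These theorems concern algebraic subvarieties and use global monodromy.
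* **Fixed points inside a leaf.** The orbital rigidity theorem of Chai and Oort [CO2] describes invariant formal subvarieties of a leaf at a fixed point *of that leaf*. For isoclinic $X_0$, the leaf through the closed point is zero-dimensional.

To my knowledge, the problem for general isoclinic $X_0$, including supersingular points of $\mathcal A_g$, has remained open. We solve it here.

### 1.2. Results

A *Tate tensor* of a $p$-divisible group is a global section $s$ of a tensor construction on its Dieudonné crystal such that $\varphi(s)=p^ns$ for some $n\in\mathbb Z$. A *datum* consists of:

* a nonzero quotient $R'$ of $R$;
* a family of Tate tensors of $\mathcal X_{R'}$;
* a closed subgroup $\Gamma\subset\operatorname{Aut}(X_0)$ preserving $\operatorname{Spec}R'$.

Let $G_0\subset \mathrm{GL}(\mathbb D(X_0)[1/p])$ be the stabilizer of the closed fibres of the tensors. Call the datum *basic* if the $W(k)[1/p]$-span of $\operatorname{Lie}\Gamma$ is $\operatorname{Lie}G_0$.

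**Main example.** Let $X_0$ be isoclinic, with any family of endomorphisms and polarizations, possibly empty. Let $R'$ be the deformation ring of this structure, and let $\Gamma$ be open in its automorphism group. Then $\operatorname{Lie}G_0$ is an isocrystal of slope zero, so it is spanned by its Frobenius invariants. Thus the datum is basic.

Let $C\supset k$ be a complete, algebraically closed, nontrivially valued nonarchimedean field in which $k$ is trivially valued. Let $\mathfrak D$ be the open unit polydisc over $C$ with coordinates $t_i$. A point $x\in\mathfrak D(C)$ is a local $k$-homomorphism $R\to\mathcal O_C$. It gives a group $\mathcal X_x$ over $\mathcal O_C$, with generic fibre $X_x$. Let $\mathfrak D'\subset\mathfrak D$ be the subspace defined by $R'$. The *central leaf* of $x\in\mathfrak D'(C)$ is
$$\mathcal C(x)=\{y\in\mathfrak D'(C):X_y\cong X_x\}.$$
Each $\gamma\in\Gamma$ gives an isomorphism $\gamma_*:\mathcal X_x\to\mathcal X_{\gamma x}$, so $\Gamma x\subset\mathcal C(x)$.

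**Theorem A.** *Fix a basic datum and $x\in\mathfrak D'(C)$. Every germ of an analytic function at $x$ that vanishes on $\Gamma x$ near $x$ vanishes on $\mathcal C(x)$ near $x$.*

**Corollary B.** *Fix a basic datum.*

1. *A prime $\mathfrak p\subset R'$ is stable under an open subgroup of $\Gamma$ if and only if it is saturated in the following sense: for every $C$ and every zero $x\in\mathfrak D'(C)$ of $\mathfrak p$, the ideal $\mathfrak p$ vanishes on $\mathcal C(x)$ near $x$.*
2. *Let $\mathfrak q'\subset\mathfrak q$ be primes of $R'$ at which $\mathcal X$ is geometrically isomorphic to the same $p$-divisible group over $k$. Then every $\Gamma$-stable ideal contained in $\mathfrak q$ is contained in $\mathfrak q'$.*

In dimension one the leaves are the height strata, so (2) recovers the characteristic $p$ theorem of [Ma, OAI]. At a supersingular point of $\mathcal A_g$, it shows for example that every nonzero invariant ideal contains a power of the Hasse invariant.

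**Corollary C.** *Let $n\ge3$ be prime to $p$, and let $\ell\nmid pn$ be prime. Suppose $x\in\mathcal A_{g,n}(\mathcal O_C)$ reduces to a supersingular $k$-point. Then an analytic germ at $x$ that vanishes on the $\ell$-power Hecke orbit of $x$ near $x$ vanishes on the central leaf near $x$.*

The basic hypothesis cannot be dropped. If $X_0$ is ordinary and $R'=R$, the origin is fixed but its leaf is all of $\mathfrak D$. Without that hypothesis we still prove that orbit closures are homogeneous.

**Theorem D.** *Let $X_0$, the closed subgroup $\Gamma\subset\operatorname{Aut}(X_0)$, and $x\in\mathfrak D(C)$ be arbitrary. The smallest analytic germ at $x$ containing the germ of $\Gamma x$ is smooth. Its completion is the orbit of the origin under a unipotent group $\exp\widetilde{\mathfrak u}$ of self-quasi-isogenies of $X_x$.*

The group is defined in §2. "Orbit" means that the completion is stable under the group and is the smallest closed formal subscheme through which the orbit map factors.

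### 1.3. Method

The starting point is the method of Goren and Kassaei [GK] for modular curves. They regard the Hecke branches returning to a supersingular disc as a group of automorphisms of the special fibre. They linearize its action by the Gross–Hopkins period map, and then use its Zariski density.

We work in characteristic $p$, where that period map is unavailable. In §4 we replace the Hodge filtration by de Jong's reverse slope filtration [dJ], which is overconvergent and gives an equivariant period. This shows that the local monodromy of an orbit closure is as large as possible, in the spirit of D'Addezio's parabolicity theorem [D].

To pass from monodromy to dimension we need homogeneity, as in the strategy of [DvH]. We have no fixed point at which to apply orbital rigidity. Instead, §3 shows that the jets of an orbit closure are constant, an idea borrowed from Gromov's open-dense orbit theorem [Gr].

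## 2. Unipotent groups of quasi-isogenies

In this section the valuation on $C$ plays no role.

### 2.1. Standard facts

Put $L=W(C)[1/p]$. We use covariant Dieudonné theory, with slopes in $[-1,0]$ as in [CS]. Fix a $p$-divisible group $X$ over $C$, with isocrystal $N=\bigoplus N_\lambda$. Put
$$\mathfrak n=\bigoplus_{\mu<\lambda}\operatorname{Hom}(N_\lambda,N_\mu)\subset\operatorname{End}(N).$$

A *test ring* is a quotient $S$ of a perfect $C$-algebra by a finitely generated ideal. Write $B(S)=B^+_{\rm cris}(S)$.

An isocrystal $\mathfrak a$ with slopes in $[-1,0)$ comes from a connected $p$-divisible group $H$. Denote its universal cover by
$$\widetilde{\mathfrak a}=\varprojlim_pH=\bigcup_mp^{-m}T_pH.$$
This is a functor on $C$-algebras, and $T_pH$ is an affine group scheme. We use the following facts.

**(F1)** We have $\widetilde{\mathfrak a}\cong\operatorname{Spf}C[[y_1^{1/p^\infty},\dots,y_a^{1/p^\infty}]]$. Its points are unchanged by nilpotent thickenings. On test rings, $\widetilde{\mathfrak a}(S)=(\mathfrak a\otimes B(S))^{\varphi=1}$ [SW, Proposition 3.1.3 and Theorem A]. In particular, $\varphi$-equivariant multilinear maps induce multilinear maps of these functors.

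**(F2)** The functor $\widetilde{\mathfrak n}$ is a nilpotent algebra of quasi-endomorphisms of $X$. For a $C$-algebra $P$ with connected spectrum,
$$\operatorname{End}(X_P)[1/p]=\operatorname{End}(X)[1/p]\oplus\widetilde{\mathfrak n}(P).$$
On test rings this identification is induced by the Dieudonné functor [CS, §§4.1–4.2].

**(F3)** For $S=\mathcal O_{\overline L}/p$, the ring $B(S)$ is a domain, and $\widetilde{\mathfrak a}(S)$ spans $\mathfrak a\otimes\operatorname{Frac}B(S)$. This follows from the crystalline comparison theorem for a lift of $H$ to $W(C)$ [Fo].

A $\varphi$-stable Lie subalgebra $\mathfrak u\subset\mathfrak n$ thus defines a subgroup functor $\exp\widetilde{\mathfrak u}\subset1+\widetilde{\mathfrak n}$.

Let $\mathscr D=\operatorname{Spf}C[[\xi]]$ be the deformation space of $X$, where $\xi$ is a tuple of coordinates. It is the completion of the characteristic $p$ Rapoport–Zink space [RZ] at its base point $0$. Its $P$-points are pairs $(Y,\rho)$, where $\rho:Y\to X_P$ is a quasi-isogeny that is an isomorphism modulo a nilpotent ideal. The group $1+\widetilde{\mathfrak n}$ has no nontrivial points over reduced rings. It therefore preserves this completion, acting by $g(Y,\rho)=(Y,g\rho)$.

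### 2.2. Geometrically constant families

**Lemma 2.1.** *Let $P$ be a $C$-algebra that is a domain, and let $Y$ be a $p$-divisible group over $P$. Let $\Omega\supset P$ be an algebraically closed field.*

1. *If $P$ is noetherian and $Y$ has fibre isomorphic to $X$ at a Zariski dense set of $C$-points, then $Y_\Omega\cong X_\Omega$.*
2. *Suppose $P$ is perfect, its localizations at maximal ideals are strictly henselian, and $Y$ has constant Newton polygon. Then every isomorphism $X_\Omega\to Y_\Omega$ is defined over $P$.*

*Proof.* (1) The image of $\operatorname{Isom}(X[p^n]_P,Y[p^n])$ in $\operatorname{Spec}P$ is constructible and dense, so it contains the generic point. Over an algebraically closed field, a $p$-divisible group is determined by its $p^n$-torsion for some $n$ depending only on its height [Oo, §1].

(2) Since $P$ is the intersection of its localizations, we may assume it is local. Over a strictly henselian perfect ring, passage to the special fibre is an equivalence on $p$-divisible groups of constant Newton polygon up to isogeny [CS, Lemma 4.3.15]. Thus there is a quasi-isogeny $X_P\to Y$. As $\operatorname{End}(X_\Omega)=\operatorname{End}(X)$, every isomorphism $\alpha$ over $\Omega$ is defined over $P$ as a quasi-isogeny. A homomorphism $p^n\alpha$ kills $X[p^n]$ over $\Omega$, hence over $P$. So $\alpha$ is a homomorphism over $P$. The same applies to $\alpha^{-1}$. ∎

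Let $(\Lambda,\mathfrak m)$ be a complete noetherian local $C$-algebra that is a domain with residue field $C$. Let $Y/\Lambda$ be a deformation of $X$ whose geometric generic fibre is isomorphic to $X$. Its Newton polygon is constant by semicontinuity. Lemma 2.1 gives a unique isomorphism
$$\alpha:X_{\Lambda^{\rm perf}}\xrightarrow{\sim}Y_{\Lambda^{\rm perf}}$$
that is the identity at the closed point.

Put $S_m=\Lambda^{\rm perf}/\mathfrak m^m\Lambda^{\rm perf}$. A discrete valuation dominating $\Lambda$ extends to a real valuation on $\Lambda^{\rm perf}$, so
$$\Lambda\longrightarrow\varprojlim S_m\quad\text{is injective.}\tag{2.1}$$
The map $\Lambda\to S_1$ factors through $C$, so $Y_{S_1}=X_{S_1}$. Lift this identity to a quasi-isogeny $\rho_m:Y_{S_m}\to X_{S_m}$. By (F2),
$$u_m:=\rho_m\alpha\in1+\widetilde{\mathfrak n}(S_m),\qquad (Y_{S_m},\rho_m)=u_m\cdot0\ \text{ in }\mathscr D(S_m).\tag{2.2}$$
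Define $\mathfrak u(Y)\subset\mathfrak n$ to be the smallest $\varphi$-stable Lie subalgebra such that $\log u_1\in\mathfrak u(Y)\otimes B(S_1)$. By (F1), all $u_m$ belong to $\exp\widetilde{\mathfrak u(Y)}$.

**Lemma 2.2.** *The algebra $\mathfrak u(Y)$ annihilates the closed fibre $s_0$ of any Tate tensor $s$ of $Y$.*

*Proof.* The tensor $\alpha^*s$ solves an equation $\varphi(v)=p^nv$ in a constant isocrystal over a perfect domain. By Dieudonné–Manin it is constant, so it equals $s_0$. Under $Y_{S_1}=X_{S_1}$ we also have $s=s_0$. Thus $u_1$ fixes $s_0$. The annihilator of $s_0$ in $\mathfrak n$ is a $\varphi$-stable Lie subalgebra, so it contains $\mathfrak u(Y)$. ∎

### 2.3. Closed subgroups

**Lemma 2.3.** *Let $E=\bigcup E_n$ be an increasing union of affine $C$-group schemes, and let $\pi:E\to\widetilde{\mathfrak a}$ be a homomorphism. If $\pi$ is not fpqc-surjective, there are a connected $p$-divisible group $H'$ with isocrystal $\mathfrak a'$ and a nonzero morphism $q:\mathfrak a\to\mathfrak a'$ such that $q\pi$ takes values in $T_pH'$.*

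*Proof.* Each $E_n$ maps into some $p^{-m}T_pH$, and is faithfully flat over its image $E_n'$, which is a closed subgroup scheme. Let $K_n$ be the image of $E_n'$ in $H$. These are increasing finite subgroup schemes.

Let $D$ be the contravariant Dieudonné module of $H$, and let $Q_n\subset D$ be the kernel of restriction to $K_n$. If $\bigcap Q_n\ne0$, this Dieudonné submodule defines a nonzero map $H\to H'$ killing all $K_n$. This gives the required $q$.

Otherwise, fix $m\ge1$. By Chevalley's lemma, $Q_n\subset p^mD$ for large $n$, so $K_n\supset H[p^m]$. Thus $E_n'\cap p^{-m}T_pH$ surjects onto $p^{-m}T_pH/T_pH$. Its image $J'$ in each finite quotient $J=p^{-m}T_pH/p^iT_pH$, $i\geq0$, satisfies $J'+pJ=J$. Hence $J'=J$. Passing to the limit gives $E_n'\supset p^{-m}T_pH$. So $\pi$ is surjective. ∎

**Proposition 2.4.** *Suppose $\Lambda=C[[T_1,\dots,T_e]]$, and put $\mathfrak u=\mathfrak u(Y)$. Every closed subgroup functor $\Sigma\subset1+\widetilde{\mathfrak n}$ containing all $u_m$ contains $\exp\widetilde{\mathfrak u}$.*

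*Proof.* Choose an isogeny from $X$ to a sum of isoclinic groups with distinct slopes, ordered by slope. The block triangular matrices $1+(g_{ij})$ for which all $p^{n|i-j|}g_{ij}$ are homomorphisms form an affine group scheme. These exhaust $1+\widetilde{\mathfrak n}$. Thus Lemma 2.3 applies to its closed subgroups.

Set $\mathfrak u^1=\mathfrak u$, $\mathfrak u^{j+1}=[\mathfrak u,\mathfrak u^j]$, and $\mathfrak a_j=\mathfrak u^j/\mathfrak u^{j+1}$. The logarithm gives homomorphisms
$$\pi_j:\Sigma\cap\exp\widetilde{\mathfrak u^j}\longrightarrow\widetilde{\mathfrak a_j}.$$
We show that they are all fpqc-surjective.

If $\pi_1$ is not, take $q$ from Lemma 2.3. The points $q\pi_1(u_m)$ all lie in the affine scheme $T_pH'$, on which the coordinates of (F1) are nilpotent. But $\varprojlim S_m=C[[T^{1/p^\infty}]]$ is reduced. Hence these points vanish. The inverse image of $\ker q$ in $\mathfrak u$ is then a proper $\varphi$-stable Lie subalgebra contradicting the minimality of $\mathfrak u$.

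Suppose that $\pi_1$ and $\pi_j$ are surjective but $\pi_{j+1}$ is not, and take the corresponding $q$. Let $a\in\widetilde{\mathfrak a_1}(S)$ and $b\in\widetilde{\mathfrak a_j}(S)$. Lifting them fpqc-locally and taking a commutator shows that $q[a,b]\in T_pH'(S)$. Replacing $a$ by $p^{-i}a$ gives
$$q[a,b]\in\bigcap_ip^iT_pH'(S)=0.$$
By (F3), $q$ kills $[\mathfrak a_1,\mathfrak a_j]=\mathfrak a_{j+1}$. This is a contradiction.

Membership in a closed subfunctor is fpqc-local. Descending induction on $j$ now gives $\exp\widetilde{\mathfrak u^j}\subset\Sigma$. ∎

## 3. Proof of Theorem D

Put $X=X_x$. We use one consequence of the rigidity of quasi-isogenies: *the automorphism group of a $p$-divisible group acts on each infinitesimal neighbourhood of the origin of its deformation space through a finite discrete quotient.* Indeed, a fixed power of $p$ times any endomorphism lifts to that neighbourhood.

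**Step 1: the germ.** The group $\Gamma$ acts continuously and isometrically on $\mathfrak D(C)$. Let $\Delta_n\subset\mathfrak D$ be closed balls centred at $x$ with radii decreasing to zero. The stabilizer $\Gamma_n$ of $\Delta_n$ is open, and $\Gamma_nx=\Gamma x\cap\Delta_n$.

Let $Z_n$ be the reduced Zariski closure of $\Gamma_nx$ in the affinoid $\Delta_n$. Its smooth locus is open, dense and $\Gamma_n$-stable. It therefore meets the orbit, and hence contains $x$. The germs $(Z_n,x)$ are smooth and decreasing, so they are constant for $n\ge n_0$. This is the germ in Theorem D.

Replace $\Gamma$ by $\Gamma_{n_0}$. Choose a neighbourhood of $x$ in $Z_{n_0}$ of the form
$$Z=\operatorname{Sp}A_0,\qquad A_0=C\langle T_1,\dots,T_e\rangle,\qquad T(x)=0.$$
A function on $Z$ vanishing on $\Gamma x\cap Z$ vanishes on $Z_n$ for large $n$, so it is zero. Thus $\Gamma x\cap Z$ is Zariski dense in $Z$, and this remains true when $Z$ is shrunk.

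By Lemma 2.1(1), the geometric generic fibre of $\mathcal X_{A_0}$ is isomorphic to $X$. The closed locus where the Newton polygon jumps therefore misses $x$. Shrink $Z$ so that the Newton polygon is constant.

**Step 2: trivialization.** Put $\Lambda=C[[T]]$. Let $\Omega$ be an algebraic closure of $\operatorname{Frac}\Lambda$, and let $K\subset\Omega$ be the algebraic closure of $\operatorname{Frac}A_0$. Let $\overline A$ be the integral closure of $A_0$ in $K$. It is perfect, and its local rings are strictly henselian.

By Lemma 2.1(2), an isomorphism $\alpha:X_K\to\mathcal X_K$ is defined over both $\overline A$ and $\Lambda^{\rm perf}$. Normalize it by an element of $\operatorname{Aut}(X)$ to be the identity at the closed point of $\Lambda^{\rm perf}$. We obtain $u_m$ and $\mathfrak u=\mathfrak u(\mathcal X_\Lambda)$ as in §2.2.

The Kodaira–Spencer map of $\mathcal X/R$ is a map of free $R$-modules and is bijective at the closed point. It is therefore an isomorphism. So for every $z\in\mathfrak D(C)$, the completion of $\mathfrak D$ at $z$ is the deformation space of $X_z$. In particular we have a closed immersion
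$$\iota:\widehat Z=\operatorname{Spf}\Lambda\hookrightarrow\mathscr D.$$

**Step 3: the jets are constant.** Let $P$ be $\overline A$ or $\Lambda^{\rm perf}$. Pull $\mathcal X$ back along the Taylor map
$$A_0\to P[[T']],\qquad f(T)\mapsto f(T+T'),$$
and identify its restriction to $T'=0$ with $X_P$ by $\alpha^{-1}$. This defines
$$c_P:\operatorname{Spf}P[[T']]\longrightarrow\mathscr D_P.$$
By Step 2 its cotangent map is surjective at every maximal ideal of $P$. Hence
$$P[[\xi]]/(\xi)^n\longrightarrow P[[T']]/(T')^n$$
is surjective. It defines a morphism $g_n$ from $\operatorname{Spec}P$ to a Grassmannian of quotients of $C[[\xi]]/(\xi)^n$.

Take $P=\overline A$, and let $\bar z$ lie over $z=\gamma x\in Z$. The element $\gamma$ identifies the germs $(Z,x)$ and $(Z,z)$ together with their families of $p$-divisible groups. Therefore $g_n(\bar z)$ is the translate of the corresponding jet of $\widehat Z$ by
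$$\alpha_{\bar z}^{-1}\gamma_*\in\operatorname{Aut}(X).$$
There are only finitely many such translates.

The points $\bar z$ are Zariski dense, because every nonzero element of $\overline A$ divides a nonzero element of $A_0$. Since $\overline A$ is a domain, $g_n$ is constant.

The constructions for $\overline A$ and $\Lambda^{\rm perf}$ agree over $\Omega$. Thus $g_n$ is also constant over $\Lambda^{\rm perf}$, where its value at the closed point is the jet of $\widehat Z$. As this holds for all $n$, the map $c_{\Lambda^{\rm perf}}$ is an isomorphism onto $\widehat Z_{\Lambda^{\rm perf}}$.

**Step 4: the stabilizer.** Base change to $S_m$. There $T$ is nilpotent, so $T'\mapsto T+T'$ defines an isomorphism $\tau:\operatorname{Spf}S_m[[T']]\to\widehat Z_{S_m}$.

The maps $c_{S_m}$ and $\iota\tau$ classify the same $p$-divisible group. Their framings at $T'=0$ are $\alpha^{-1}$ and $\rho_m$, respectively. By rigidity and (2.2),
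$$u_m\circ c_{S_m}=\iota\circ\tau.$$
Hence $u_m$ preserves $\widehat Z_{S_m}$.

The stabilizer of $\widehat Z$ in $1+\widetilde{\mathfrak n}$ is a closed subgroup functor. Indeed, it is defined by the vanishing of the coefficients of $f\circ g^{\pm1}\circ\iota$, for $f$ in the ideal of $\widehat Z$. By Proposition 2.4 it contains $\exp\widetilde{\mathfrak u}$.

Finally, a function vanishing on the orbit of $0$ vanishes at each $u_m\cdot0$. By (2.1) and (2.2) it vanishes on $\widehat Z$. This proves Theorem D. ∎

## 4. The period argument

Now assume that the datum is basic and that $x\in\mathfrak D'(C)$. Keep the notation of §3. The map $R\to A_0$ takes values in $\mathcal O_C\langle T\rangle$. It factors through $R'$ by density of the orbit.

Let $\mathfrak g\subset\operatorname{End}(N)$ be the annihilator of the tensors at $x$. Lemma 2.2 gives $\mathfrak u\subset\mathfrak g\cap\mathfrak n$.

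**Proposition 4.1.** *We have $\mathfrak u=\mathfrak g\cap\mathfrak n$.*

We will construct a series with coefficients in a subfield $F\subset L$. Over $L$, its coefficients are controlled by $\mathfrak u$. Over a different completion of $F$, it converges and computes the action of $\Gamma$.

### 4.1. Coefficient rings

Put $\mathbb A=W(\mathcal O_C)$. Let $\mathbb A\langle T\rangle$ be the $(p,[\varpi])$-adic completion of $\mathbb A[T]$, for any pseudo-uniformizer $\varpi$ of $C$. It lifts $\mathcal O_C\langle T\rangle$, which has $p$-basis $T$.

Evaluating the Dieudonné crystal of $\mathcal X$ gives a free $\mathbb A\langle T\rangle$-module $M$ with connection $\nabla$. The transition isomorphisms of the crystal are given by Taylor's formula [BM, §1.3]. For $z\in Z(C)$, write $M_z$ for the specialization at $T=[T(z)]$. Then $N=M_x\otimes_{\mathbb A}L$.

Let $A=A_0^{\rm perf}$ with its Gauss norm, and let $A^+=\mathcal O_C\langle T\rangle^{\rm perf}$. Embed $\mathbb A\langle T\rangle$ in $W(A^+)$ by $T\mapsto[T]$.

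For a perfect domain $P$ with a nonarchimedean absolute value, and $0<r<1$, put
$$W_r(P)=\Big\{\sum_{i\ge0}p^i[a_i]\in W(P):|a_i|r^i\to0\Big\},\qquad \Big\|\sum p^i[a_i]\Big\|=\max_i|a_i|r^i.$$
This is a ring with a multiplicative nonarchimedean norm [KL, §§4.1 and 5.1].

Through its image in $W(C[[T^{1/p^\infty}]])$, every $f\in W(A)$ has an expansion
$$\sum_\beta f_\beta T^\beta,\qquad \beta\in\mathbb Z[1/p]_{\ge0}^e,\quad f_\beta\in W(C).$$
If $f\in W_r(A)$, then
$$f_\beta\in W_r(C),\qquad\|f_\beta\|\to0,\qquad f(z)=\sum_\beta f_\beta[T(z)]^\beta\quad(z\in Z(C)).\tag{4.1}$$
To see this for $f\in W(A^+)$, note that this ring is the $p$-adic completion of $\bigcup_n\mathbb A\langle T^{1/p^n}\rangle$, and that $(p,[\varpi])$-adic convergence implies norm convergence. A general $f\in W_r(A)$ is a sum $\sum p^i[\lambda_i][b_i]$ with $\lambda_i\in C$, $b_i\in A^+$ and $|\lambda_i|r^i\to0$. Summing the expansions of the $[b_i]$ gives (4.1).

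### 4.2. The overconvergent line

Let $h_1,\dots,h_l$ be the dimensions of the nonzero subspaces $N^{\ge\lambda}=\bigoplus_{\mu\ge\lambda}N_\mu$. Put
$$V(-)=\bigotimes_i\textstyle\bigwedge^{h_i}(-).$$
The largest slope $\sigma$ of $V(N)$ has multiplicity one, so it is an integer. Its line is the Plücker point of the flag $(N^{\ge\lambda})$. The stabilizer of this line in $1+\mathfrak n$ is trivial.

**Lemma 4.2.** *After shrinking $Z$, there are $r\in(0,1)$ and $w\in V(M)\otimes W_r(A)$ such that $w(z)$ spans the line of slope $\sigma$ for every $z\in Z(C)$. Moreover, writing $w_0=w(x)$, we have $w=b\,\alpha(w_0)$ for some $b\in W(\Lambda^{\rm perf})$.*

*Proof.* Choose a primitive vector of $V(M_x)\otimes W(C)$ fixed by $\Psi=p^\sigma\varphi^{-1}$. Let $v\in V(M)\otimes W(\overline A)$ be its image under $\alpha$. Write $v_j$ for its coordinates in a basis of $V(M)$, and $\bar v_j$ for their reductions modulo $p$.

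The primitive $\Psi$-fixed vectors over $W(K)$ form $\mathbb Z_p^\times v$. So $\operatorname{Gal}(K/\operatorname{Frac}A)$ multiplies $v$ by elements of $\mathbb Z_p^\times$. Since $A$ is normal, $\bar v_j^{\,p-1}\in A$. One of these, say the first, is nonzero at $x$. Shrink $Z$ so that it is a unit. Then $w=v/v_1$ has coordinates in $W(A)$. It remains to bound them.

Extend the Gauss norm to $K$, and let $\mathcal O$ be its valuation ring. Put $\mathcal V=V(M)\otimes W(K)$. The operator $\Psi$ has slope zero on the line of $v$ and positive slopes on its complement. Hence there is $a\ge1$ such that
$$\Psi^n(p^a\mathcal V)\subset p\mathcal V\qquad(n\ge0).$$
Choose a sufficiently small $0\ne c\in\mathcal O$, and a vector $v^{(0)}\equiv[c]v\pmod{p^a}$ with coordinates in $W(\mathcal O)$. Then
$$v^{(n)}:=\Psi^nv^{(0)}\equiv[c^{1/p^n}]v\pmod p.$$
Because $\mathcal X$ is defined over $A^+$, the matrix of $\Psi$ has entries in $W(A^+)[1/p]$. So $v^{(n)}$ has coordinates in $W(\mathcal O)[1/p]\cap W(K)=W(\mathcal O)$.

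Fix $0<\epsilon<|c\bar v_1|\le1$. The reduction of $v_1^{(n)}$ has absolute value at least $\epsilon$. Expand $1/v_1^{(n)}$ as a geometric series. This shows that every coordinate $\sum p^i[a_i]$ of $v^{(n)}/v_1^{(n)}$ satisfies
$$|a_i|\le\epsilon^{-i-1}.$$
The component of $v^{(n)}$ in the positive-slope complement tends $p$-adically to zero. Hence $v^{(n)}/v_1^{(n)}\to w$ $p$-adically, and the same bounds hold for $w$. Any $r<\epsilon$ works. ∎

Let $F=\operatorname{Frac}W_r(C)\subset L$, and let $\widehat F$ be its completion for $\|\cdot\|$. Let $G\subset\mathrm{GL}(M_x\otimes F)$ be the stabilizer of the tensors at $x$. Both $G$ and $w_0$ are defined over $F$, and $\operatorname{Lie}G_L=\mathfrak g$.

### 4.3. Proof of Proposition 4.1

Fix $m\ge1$ and a basis $(e_j)$ of $V(M)^{\otimes m}$. Put
$$\Theta(e_j)=\sum_{n\in\mathbb N^e}(\nabla_{\partial/\partial T}^{\,n}e_j)|_{T=0}\,\frac{T^n}{n!}.$$
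Write $w^{\otimes m}=\sum f_je_j$ with $f_j\in W_r(A)$, and expand formally:
$$\sum_jf_j\Theta(e_j)=\sum_\beta c_\beta T^\beta.\tag{4.2}$$
Each $c_\beta$ is a finite sum, since only integer indices $n\le\beta$ contribute. By (4.1), $c_\beta\in V(M_x)^{\otimes m}\otimes F$. Let $E_m$ be the $F$-span of these coefficients.

**An upper bound over $L$.** We claim that
$$E_m\otimes_FL\subset\operatorname{span}_L\big(\exp(\mathfrak u)\,w_0^{\otimes m}\big).\tag{4.3}$$
Here $S_1=C[T^{1/p^\infty}]/(T)$, and $A_{\rm cris}(S_1)$ is the $p$-adic completion of
$$\bigoplus_\beta W(C)\,T^\beta/\lfloor\beta\rfloor!.$$
On this divided power thickening, the identity $\mathcal X_{S_1}=X_{S_1}$ induces $\Theta$. So (4.2) is the expansion of $\Theta(w^{\otimes m})$. By definition, $u_1$ acts as $\Theta\circ\alpha$. Lemma 4.2 gives
$$\Theta(w^{\otimes m})=b^m\,u_1w_0^{\otimes m}.$$
An $L$-linear functional vanishing on the right side of (4.3) kills this vector, because $u_1\in\exp(\mathfrak u\otimes B(S_1))$. It therefore kills every coefficient $c_\beta$. This proves (4.3).

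**A lower bound over $\widehat F$.** We claim that
$$\operatorname{span}_{\widehat F}\big(G^\circ(\widehat F)\,w_0^{\otimes m}\big)\subset E_m\otimes_F\widehat F.\tag{4.4}$$
Choose $\varpi\in C$ with $0<|\varpi|<r=\|p\|$. The elements $[\varpi]^n/n!$ have norm at most one and tend to zero. Thus $\mathbb A\to\widehat F$ extends to $A_{\rm cris}(\mathcal O_C/\varpi)$.

For $\gamma$ in a sufficiently small open subgroup of $\Gamma$, the point $z=\gamma x$ lies in $Z$ and satisfies $T(z)\equiv0\pmod\varpi$. The identity $\mathcal X_z=\mathcal X_x$ modulo $\varpi$ induces
$$\Theta_z:M_z\otimes\widehat F\xrightarrow{\sim}M_x\otimes\widehat F.$$
It is given by substituting $T=[T(z)]$ in the Taylor series. By (4.1) we may multiply the convergent series in (4.2), obtaining
$$\Theta_z(w(z)^{\otimes m})=\sum_\beta c_\beta[T(z)]^\beta\in E_m\otimes_F\widehat F.$$
The isomorphism $\gamma_*:M_x\to M_z$ commutes with Frobenius, so $\gamma_*w_0$ is a nonzero $F$-multiple of $w(z)$. Hence, with $h_\gamma=\Theta_z\circ\gamma_*$,
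$$h_\gamma w_0^{\otimes m}\in E_m\otimes_F\widehat F.\tag{4.5}$$

We now identify $h_\gamma$. Let $I\subset\mathcal O_C/\varpi$ be the nilpotent ideal generated by the $t_i(x)$. The identity $\mathcal X_x=X_0$ modulo $I$ lifts to a quasi-isogeny $\rho_x:\mathcal X_x\to X_0$ over $\mathcal O_C/\varpi$. The definition of the action gives $\rho_z\gamma_*=\gamma\rho_x$. Since $x\equiv z\pmod\varpi$, we have $\rho_z=\rho_x$. On crystals, therefore,
$$h_\gamma=\rho_x^{-1}\gamma\rho_x.$$

The quasi-isogeny $\rho_x$ matches the tensors at $x$ with those of $X_0$. Indeed, they agree modulo $I$, and a power of Frobenius on $\mathcal O_C/\varpi$ factors through the quotient by $I$. Their pullbacks by that power thus agree. The equation $\varphi(s)=p^ns$ then shows that the tensors agree.

Consequently $\rho_x$ identifies $G_{\widehat F}$ with $(G_0)_{\widehat F}$. Since the datum is basic, every sufficiently small open subgroup of $\Gamma$ is Zariski dense in $G_0^\circ$. Now (4.5) implies (4.4).

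**Comparison.** For a subset of projective space, the span of the $m$-th tensor powers of its points has dimension equal to the value at $m$ of the Hilbert function of its Zariski closure. Comparing both (4.3) and (4.4) with $\dim_FE_m$, for all $m$, gives
$$\dim\big(G^\circ\cdot[w_0]\big)\le\dim\big(\exp(\mathfrak u)\cdot[w_0]\big)\le\dim_L\mathfrak u.$$
The orbit on the left is defined over $F$, so its dimension may be computed over $L$. There the subgroup $\exp(\mathfrak g\cap\mathfrak n)\subset G_L^\circ$ acts on $[w_0]$ with trivial stabilizer. Hence
$$\dim_L(\mathfrak g\cap\mathfrak n)\le\dim_L\mathfrak u.$$
Together with $\mathfrak u\subset\mathfrak g\cap\mathfrak n$, this proves the proposition. ∎

## 5. Proofs of Theorem A and the corollaries

Continue with a basic datum. Let $\widehat{\mathcal O}$ be the completed local ring of $\mathfrak D$ at $x$, so that $\mathscr D=\operatorname{Spf}\widehat{\mathcal O}$. Let $J$ be the ideal of $\widehat Z$. It contains every analytic germ vanishing on $\Gamma x$ near $x$.

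**Proposition 5.1.** *Let $\mathfrak Q\subset\widehat{\mathcal O}$ be a prime, and put $\Lambda'=\widehat{\mathcal O}/\mathfrak Q$. Suppose that $R\to\Lambda'$ factors through $R'$, and that the geometric generic fibre of $\mathcal X_{\Lambda'}$ is isomorphic to $X$. Then $J\subset\mathfrak Q$.*

*Proof.* Apply §2.2 to $\mathcal X_{\Lambda'}$, obtaining elements $u_m'$. By Lemma 2.2 and Proposition 4.1, they lie in $\exp\widetilde{\mathfrak u}$. By Theorem D, the points $u_m'\cdot0$ lie on $\widehat Z$. Equations (2.1) and (2.2) show that $J$ maps to zero in $\Lambda'$. ∎

**Proof of Theorem A.** Let $\mathcal Y$ be the reduced Zariski closure of $\mathcal C(x)\cap\Delta_1$ in $\Delta_1$. It is contained in $\mathfrak D'$. By Lemma 2.1(1), the geometric fibre of $\mathcal X$ at each generic point of $\operatorname{Spec}\mathcal O(\mathcal Y)$ is isomorphic to $X$.

By flatness of completion, every minimal prime of $\widehat{\mathcal O}_{\mathcal Y,x}$ lies over one of these generic points. Proposition 5.1 shows that $J$ lies in all these minimal primes. Thus an analytic germ in $J$ is nilpotent in $\widehat{\mathcal O}_{\mathcal Y,x}$, and hence in the analytic local ring. It therefore vanishes on $\mathcal Y$ near $x$. ∎

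**Proof of Corollary B.** Every prime of $R'$ is the kernel of a point $x:R'\to\mathcal O_C$ for some $C$. For a nonmaximal prime, choose a discrete valuation dominating the quotient and take a completed algebraic closure. For the maximal ideal, take $x=0$.

(1) An invariant prime is saturated by Theorem A. Conversely, let $\mathfrak p$ be saturated and choose $x$ with kernel $\mathfrak p$. For $\gamma$ in a small open subgroup, $\gamma x$ is close to $x$ and lies in $\mathcal C(x)$. Hence $\mathfrak p\subset\ker(\gamma x)=\gamma\mathfrak p$. Applying this also to $\gamma^{-1}$ gives equality.

(2) Regard the primes as primes of $R$, and choose $x$ with kernel $\mathfrak q$. We first check that $R_{\mathfrak q}\to\widehat{\mathcal O}=C[[t-t(x)]]$ is flat.

The module $\Omega_{R/\mathbb F_p}$ is free on the $dt_i$. Since $\kappa(\mathfrak q)$ is separable over $\mathbb F_p$, the map
$$\mathfrak qR_{\mathfrak q}/\mathfrak q^2R_{\mathfrak q}\longrightarrow\Omega_{R/\mathbb F_p}\otimes\kappa(\mathfrak q)$$
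is injective. So a regular system of parameters of $R_{\mathfrak q}$ maps to part of a regular system of parameters of $\widehat{\mathcal O}$. Flatness follows from the local criterion.

By going down, there is a prime $\mathfrak Q$ of $\widehat{\mathcal O}$ over $\mathfrak q'$. It satisfies the hypotheses of Proposition 5.1. A $\Gamma$-stable ideal contained in $\mathfrak q$ vanishes on $\Gamma x$, so it maps into $J\subset\mathfrak Q$. It is therefore contained in $\mathfrak q'$. ∎

**Proof of Corollary C.** By Serre–Tate theory, the residue disc of $x$ is the space $\mathfrak D'$ of the polarized $p$-divisible group $(X_0,\lambda_0)$ of the special fibre. Take $\Gamma=\operatorname{Aut}(X_0,\lambda_0)$.

The polarization-preserving self-quasi-isogenies of the supersingular abelian variety form an inner form of $\mathrm{Sp}_{2g}$, which is split at $\ell$. Consider those that are isomorphisms away from $\ell$ and preserve the level structure. By strong approximation, they are dense in $\Gamma$. They act on the disc by branches of $\ell$-power Hecke correspondences, as in [GK].

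A germ vanishing on the Hecke orbit near $x$ therefore vanishes on $\Gamma x$ near $x$, by continuity. Theorem A finishes the proof. ∎
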